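\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\one}{\mathbf 1}

\title{A Nearly Tight Query Bound for Testing Cliques\\ and Colorings with Prescribed Sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
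We determine, up to logarithmic factors, the query complexity of testing for a large clique in the dense graph model. A graph is $\eps$-far from having a $\rho$-clique if every set of at least $\rho n$ vertices misses at least $\eps n^2$ edges. We give a non-adaptive tester that makes $\tilde O(\rho^2/\eps^2)$ queries, and we prove that for $\rho\le1/2$ every tester, adaptive or not, needs $\Omega(\rho^2/\eps^2)$. The best earlier upper bound was $\tilde O(\rho^5/\eps^{7/2})$. Our tester is a special case of a general result: every coloring problem with a fixed number of colors, constraints of fixed arity and prescribed class sizes can be tested with $\tilde O(1/\eps^2)$ queries. This covers equitable $k$-colorability and large $k$-colorable subgraphs, and it gives the bound $\tilde\Theta(\rho^r/\eps^2)$ for cliques in $r$-uniform hypergraphs. The proof replaces containers by the maximizer of a logarithmic barrier, which ties the description length of a near-solution to the accuracy with which its size must be measured.
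\end{abstract}

\section{Introduction}

Finding a largest clique in an $n$-vertex graph is NP-hard~\cite{Karp}, and it remains so if one asks only for an approximation within a factor $n^{0.99}$~\cite{Zuckerman}. Goldreich, Goldwasser and Ron~\cite{GGR} showed that once a gap is allowed, the presence of a linear-size clique can be decided by reading a number of adjacency matrix entries that is independent of $n$. They proved the same for $k$-colorability and for general partition problems. The two examples differ in one respect. A failure of $k$-colorability can be witnessed by a small subgraph, whereas the absence of a large clique is a statement about sizes and can only be established statistically. Measuring a size to accuracy $\eps$ takes about $1/\eps^2$ random vertices, and reading the subgraph they induce takes about $1/\eps^4$ queries. We show that almost all of these queries can be saved.

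A \emph{$\rho$-clique} in an $r$-uniform hypergraph on $n$ vertices is a set of at least $\rho n$ vertices all of whose $r$-subsets are edges. The hypergraph is \emph{$\eps$-far} from having a $\rho$-clique if at least $\eps n^r$ edges must be added to create one. A \emph{tester} may ask whether given $r$-sets are edges. With probability at least $2/3$ it must accept an input that has a $\rho$-clique and reject an input that is $\eps$-far. It is \emph{non-adaptive} if it chooses all its queries before seeing any answer. Let $Q_r(\rho,\eps)$ be the least number of queries that suffices for every $n$. The notation $\tilde O$ hides powers of $\log(1/\eps)$.

For $k$-colorability, the bounds of~\cite{GGR} were improved by Alon and Krivelevich~\cite{AK}, Sohler~\cite{Sohler} and Blais and Seth~\cite{BS23}, among others. Xu~\cite{Xu} recently showed that $O(k\log k/\eps)$ random vertices suffice, which gives $O(1/\eps^2)$ queries for fixed $k$. For $\rho$-cliques in graphs, Feige, Langberg and Schechtman~\cite{FLS} showed that $\tilde O(\rho^4/\eps^3)$ random vertices suffice and that $\tilde\Omega(\rho^3/\eps^2)$ are necessary. Blais and Seth~\cite{BS23} matched the lower bound with the container method, and Seth~\cite{Seth} made their tester tolerant up to a polylogarithmic factor.

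These results determine the number of vertices, but they determine the number of queries only up to a square~\cite{GT}. Reading the whole sample costs $\tilde O(\rho^6/\eps^4)$ queries. Blais and Seth~\cite{BS24} showed that this is not optimal by proving $Q_2(\rho,\eps)=\tilde O(\rho^5/\eps^{7/2})$, which is the best bound known to us; see also the survey~\cite{GS}. We close the remaining polynomial gap, for graphs and for hypergraphs.

\begin{theorem}\label{thm:clique}
For every $r\ge2$ there are $c,C>0$ such that, for all $0<\rho\le1/2$ and $0<\eps\le c\rho^r$,
\[
 c\,\frac{\rho^r}{\eps^2}\ \le\ Q_r(\rho,\eps)\ \le\ C\,\frac{\rho^r}{\eps^2}\log^{10}\frac1\eps .
\]
The upper bound is attained by a non-adaptive tester and also holds for $1/2<\rho\le1$.
\end{theorem}

No input is $\eps$-far when $\eps>\rho^r$, so the theorem covers the whole range of $\eps$ up to a constant factor. For graphs it improves the upper bound of~\cite{BS24} by a factor $(\rho^2/\eps)^{3/2}$ and the lower bound coming from~\cite{FLS} by a factor $1/\rho$, ignoring logarithms.

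The upper bound holds in a much wider setting. An \emph{instance} on an $n$-element set $V$ is a function $W:(V\times[k])^r\to\{0,1\}$ that is symmetric in its $r$ arguments and vanishes when two of them involve the same vertex. A \emph{query} names $r$ vertices and returns the $k^r$ values of $W$ on them. A \emph{coloring} is a map $c:V\to\{0,1,\dots,k\}$, where $0$ means uncolored. Its \emph{cost} is the fraction of tuples $(v_1,\dots,v_r)\in V^r$ that are fully colored and satisfy $W((v_1,c(v_1)),\dots,(v_r,c(v_r)))=1$. Given \emph{demands} $\rho_1,\dots,\rho_k\ge0$ with all $\rho_an$ integral, a coloring is \emph{feasible} if it uses each color $a\in[k]$ exactly $\rho_an$ times. We write $\opt$ for the least cost of a feasible coloring.

\begin{theorem}\label{thm:main}
For all $k\ge1$ and $r\ge2$ there is $C$ with the following property. Let $0<\eps\le1/2$ and $0<\rho\le1$, and suppose that $\rho_1+\dots+\rho_k\le\rho$. There is a non-adaptive algorithm that makes at most
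\[
 C\,\frac{\rho^r}{\eps^2}\log^{10}\frac1\eps
\]
queries and, with probability at least $2/3$, accepts if $\opt\le\eps/C$ and rejects if $\opt\ge\eps$. The distribution of its queries does not depend on the individual demands.
\end{theorem}

Call a graph property a \emph{$0/1$ partition property} if it asks for a partition into $k$ classes such that the vector of class sizes lies in a prescribed nonempty set, and each class and each pair of classes is complete, empty or unrestricted, according to a prescribed pattern. Examples are equitable $k$-colorability, having a $k$-colorable induced subgraph on $\rho n$ vertices, containing a complete bipartite subgraph with given side lengths, and having a bisection with no crossing edge.

\begin{corollary}\label{cor:partition}
For every $k$ there is $C$ such that, for every $0/1$ partition property with $k$ classes and every $0<\eps\le1/2$, graphs that are $(\eps/C)$-close to the property can be distinguished from graphs that are $\eps$-far from it with $C\eps^{-2}\log^{11}(1/\eps)$ non-adaptive queries.
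\end{corollary}

Polynomial bounds for these properties follow from the general results in~\cite{GGR,NR,SS}. The corollary gives the best exponent valid for the whole class. It says that prescribing the class sizes, which can square the number of vertices a tester has to see, keeps the number of queries at the $\tilde O(1/\eps^2)$ known for $k$-colorability. The restriction to complete and empty pairs matters. For Max-Cut, $O(1/\eps^2)$ vertices suffice~\cite{BK,BW}, but He~\cite{He} proved a cubic lower bound on the number of queries.

Our tester follows a scheme that goes back to~\cite{AKK,GGR}: guess the colors of a few random vertices, extend the guess to a rule for all vertices, and check the rule on fresh ones. We call the guess a \emph{seed}. Take $\rho$ to be constant. A seed of length $t$ costs about $t$ queries per vertex to evaluate, and there are $\exp(\tilde O(t))$ such seeds. Measuring all the sets they describe to accuracy $g$ therefore costs about $t^2/g^2$ queries, which is $1/\eps^2$ when $g=\eps t$. Our main structural result says that this balance can always be arranged. For some $t$, a seed of length about $t$ describes a near-solution that exceeds the demand by about $\eps t$, so its size need not be measured more finely than that. The seed is not drawn from a true solution. It is drawn from a fractional one that maximizes the logarithm of the excess minus a multiple of the cost.

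The trade-off between length $t$, degree $1/t$ and mass $\eps t$ comes from the container arguments of~\cite{BS23} and from the reconstruction lemma of~\cite{Xu}. We also borrow several general tools: the logarithmic barrier from optimization, Maurey's sampling argument~\cite{Pisier}, and the idea from multilevel Monte Carlo~\cite{Giles} of using many samples for cheap estimates and few for expensive ones. The lower bound embeds the problem of finding one biased coin among many, as in~\cite{MT}.

\section{Notation and conventions}\label{sec:notation}

The integers $k$ and $r$ are fixed, and implied constants depend only on them. Logarithms are natural unless a base is shown, and $\E_v$ is the average over $v\in V$. The letter $S$ always denotes a nonempty subset of $[k]$, and $\rho(S):=\sum_{a\in S}\rho_a$.

A \emph{weighting} is a function $x:V\times[k]\to[0,\infty)$. We write
\[
 x(v,S):=\sum_{a\in S}x(v,a),\qquad |x|:=\E_v\,x(v,[k]),\qquad
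 \langle x,f\rangle:=\E_v\sum_{a\in[k]}x(v,a)f(v,a).
\]
With each $\omega_i$ ranging over $V\times[k]$, put
\begin{align*}
 e(x_1,\dots,x_r)&:=n^{-r}\sum_{\omega_1,\dots,\omega_r}W(\omega_1,\dots,\omega_r)\,x_1(\omega_1)\cdots x_r(\omega_r),\\
 d_x(\omega)&:=n^{1-r}\sum_{\omega_2,\dots,\omega_r}W(\omega,\omega_2,\dots,\omega_r)\,x(\omega_2)\cdots x(\omega_r).
\end{align*}
We abbreviate $e(x):=e(x,\dots,x)$ and $d_x(v,S):=\min_{a\in S}d_x(v,a)$. Note that $d_x\le|x|^{r-1}$ and $\langle y,d_x\rangle=e(y,x,\dots,x)$. A coloring $c$ is identified with the weighting $y(v,a)=\one[c(v)=a]$, and its cost is then $e(y)$.

A \emph{colored tuple} is an element $(\omega_2,\dots,\omega_r)$ of $(V\times[k])^{r-1}$. It \emph{hits} $\omega$ if $W(\omega,\omega_2,\dots,\omega_r)=1$.

We use the Chernoff bounds in the following form. If $Y$ is a sum of independent $[0,1]$-valued variables, $\mu=\E Y$ and $\xi\ge0$, then
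\begin{gather}
 \Pr[Y\le\mu/2-\xi]\le e^{-\xi},\qquad \Pr[Y\ge2\mu+\xi]\le e^{-\xi},\label{eq:mult}\\
 \Pr[|Y-\mu|\ge\xi]\le2e^{-\xi^2/(3M)}\quad\text{whenever }\mu,\xi\le M.\label{eq:add}
\end{gather}

\section{Distance characterization}\label{sec:distance}

\begin{lemma}\label{lem:distance}
\begin{enumerate}
\item Let $k=1$ and $\rho_1=\lceil\rho n\rceil/n$, and let $W$ indicate the $r$-sets that are not edges of a hypergraph $H$. Then $H$ has a $\rho$-clique if and only if $\opt=0$, and it is $\eps$-far from having one if and only if $\opt\ge r!\,\eps$.
\item In any instance, a coloring $c$ that uses each color $a$ exactly $p_an$ times satisfies
\[
 \opt\le\cost(c)+r\sum_{a\in[k]}|p_a-\rho_a|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In the first part, the cost of a set is $r!/n^r$ times its number of missing edges. For the second part, uncolor the surplus vertices of each color and then fill the deficits with uncolored vertices. Each newly colored vertex adds at most $r/n$ to the cost.
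\end{proof}

Our analysis first gives a bound with factors of $\log n$. To remove them we pass to a random subset of polynomial size, using a known subsampling theorem. It is due to Alon, Fernandez de la Vega, Kannan and Karpinski~\cite{AFKK} for Boolean problems and to Barak, Hardt, Holenstein and Steurer~\cite{BHHS} in general. The following form is contained in the explicit version of~\cite{BCCFM}.

\begin{theorem}\label{thm:sub}
For every $r$ and every finite alphabet $\Sigma$ there is $C$ such that for each $0<\delta\le1/2$ there is an integer $N\in[\delta^{-2},\delta^{-C}]$ with the following property. Let $|V|\ge\delta^{-C}$, and let a function $P_{\mathbf v}:\Sigma^r\to[0,1]$ be given for each $r$-tuple $\mathbf v$ of distinct elements of $V$. For $U\subseteq V$ put
\[
 \val(U):=\max_{c:U\to\Sigma}|U|^{-r}\sum_{\mathbf v\text{ in }U}P_{\mathbf v}(c(\mathbf v)).
\]
Then a uniformly random $N$-subset $U$ satisfies $|\E\val(U)-\val(V)|\le\delta$.
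\end{theorem}

\begin{lemma}\label{lem:range}
There is $C_0=C_0(k,r)$ such that for each $0<\eps\le1/2$ there is $N\le\eps^{-C_0}$ with the following property. Suppose $n>\eps^{-C_0}$, let $U$ be a uniformly random $N$-subset of $V$, and let $\opt_U$ be the optimum of the instance induced on $U$ with demands $\lfloor\rho_aN\rfloor/N$. Then $|\opt_U-\opt|\le\eps$ with probability at least $0.99$.
\end{lemma}

\begin{proof}
It suffices to obtain an error $O(\eps)$ and then rescale $\eps$. Take $N$ from Theorem~\ref{thm:sub} with $\Sigma=\{0,\dots,k\}$ and $\delta=\eps^2$. For a coloring $c$ of $U$ define
\[
 F_U(c):=\cost_U(c)+\frac1\eps\sum_{a\in[k]}\Bigl(\frac{|c^{-1}(a)|}{|U|}-\rho_a\Bigr)^2,
\]
and define $F_V$ in the same way. Lemma~\ref{lem:distance} and the inequality $r|s|\le s^2/\eps+r^2\eps/4$ show that $\min F_V=\opt+O(\eps)$. Since $N\ge\eps^{-4}$, they also show that $\min F_U=\opt_U+O(\eps)$.

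The $a$th square is the average of $(\one[c(v_1)=a]-\rho_a)(\one[c(v_2)=a]-\rho_a)$ over $v_1,v_2\in U$. Hence $F_U(c)$ is the average over $\mathbf v\in U^r$ of $f_{\mathbf v}(c(\mathbf v))$, for functions $f_{\mathbf v}$ that do not depend on $U$ and satisfy $|f_{\mathbf v}|\le2k/\eps$. Put $P_{\mathbf v}:=\frac12-\frac{\eps}{4k}f_{\mathbf v}$. Then
\[
 \val(U)=\frac12-\frac{\eps}{4k}\min F_U+O(1/|U|),
\]
and likewise for $V$. Exchanging one element of $U$ changes $\val(U)$ by $O(1/N)$. By Azuma's inequality and Theorem~\ref{thm:sub}, we have $\val(U)=\val(V)+O(\eps^2)$ with probability at least $0.99$. In that case $\min F_U=\min F_V+O(\eps)$.
\end{proof}

\section{A reconstruction lemma}\label{sec:reconstruction}

The tester will find a weighting $x$ of small cost that is supported on a sample. This section gives a condition under which $x$ can be turned into a feasible coloring of all of $V$. For a weighting $z$ and a threshold $\tau\ge0$, give each vertex $v$ the palette $\{a:d_z(v,a)\le\tau\}$. The extent to which these palettes fail Hall's condition is
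\[
 \Delta_z(\tau):=\max\Bigl\{0,\ \max_S\Bigl(\rho(S)-\frac1n|\{v:d_z(v,S)\le\tau\}|\Bigr)\Bigr\}.
\]
We have $\Delta_z\le1$, and $\Delta_z(\tau)=0$ for $\tau\ge|z|^{r-1}$.

\begin{lemma}\label{lem:assignment}
For every weighting $z$ there is a feasible coloring $y'$ with
\[
 \langle y',d_z\rangle\le k\int_0^\infty\Delta_z(\tau)\,d\tau.
\]
\end{lemma}

\begin{proof}
Let $m:=\rho([k])n$. Consider colorings that respect the palettes at threshold $\tau$ and use each color $a$ at most $\rho_an$ times. By the defect form of Hall's theorem, the largest of them colors $m-n\Delta_z(\tau)$ vertices. For $1\le j\le m$, let $\tau_j$ be the least threshold at which this number is at least $j$.

Start with the empty coloring. In step $j$, enlarge it by one vertex along a shortest augmenting path for the palettes at threshold $\tau_j$. Such a path visits each color at most once, so at most $k$ vertices receive a new color. The step therefore increases $\langle y',d_z\rangle$ by at most $k\tau_j/n$. After $m$ steps the coloring is feasible, and
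\[
 \sum_j\tau_j=\int_0^\infty|\{j:\tau_j>\tau\}|\,d\tau=n\int_0^\infty\Delta_z(\tau)\,d\tau.\qedhere
\]
\end{proof}

Lemma~\ref{lem:assignment} controls the conflicts between $y'$ and a fixed $z$, but not the conflicts of $y'$ with itself. We control both by choosing a coloring that is nearly a best response to itself plus a multiple of $x$.

\begin{lemma}\label{lem:reconstruction}
Let $n\ge1/\rho$, let $B=B(k,r)$ be a constant, and put $\lambda:=16kr$. Let $x$ be a weighting with $|x|\le B\rho$, and let $\beta\ge0$. Suppose that every weighting $z$ with $|z|\le(1+\lambda B)\rho$ satisfies
\begin{equation}\label{eq:hyp}
 \int_0^\infty\Delta_z(\tau)\,d\tau\le16\langle x,d_z\rangle+\beta .
\end{equation}
Then $\opt=O\bigl(e(x)+\beta+\rho^{r-1}/n\bigr)$.
\end{lemma}

\begin{proof}
Choose a feasible coloring $y$ that minimizes $e(y+\lambda x)$, and put $z:=y+\lambda x$. Let $y'$ be given by Lemma~\ref{lem:assignment}.

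For each vertex on which $y$ and $y'$ differ, draw an arc on $\{0,\dots,k\}$ from its color under $y$ to its color under $y'$. There are at most $2\rho n$ arcs, and all in-degrees equal out-degrees, so the arcs split into cycles of length at most $k+1$. Recoloring along one cycle changes $y$ by a signed function $\phi$ with $\frac1n\sum_\omega|\phi(\omega)|\le2(k+1)/n$, and $y+\phi$ is again feasible. Since $|z|=O(\rho)$ and $1/n\le\rho$, the choice of $y$ gives
\[
 0\le e(z+\phi)-e(z)\le r\langle\phi,d_z\rangle+O(\rho^{r-2}/n^2).
\]
Summing over the cycles yields $\langle y,d_z\rangle\le\langle y',d_z\rangle+O(\rho^{r-1}/n)$. By \eqref{eq:hyp},
\begin{equation}\label{eq:best}
 \langle y,d_z\rangle\le16k\langle x,d_z\rangle+k\beta+O(\rho^{r-1}/n).
\end{equation}

Let $E_j\ge0$ be the value of $e$ on $j$ copies of $y$ and $r-j$ copies of $x$. Then
\[
 \langle y,d_z\rangle=\sum_{j=1}^r\binom{r-1}{j-1}\lambda^{r-j}E_j,\qquad
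 \langle x,d_z\rangle=\sum_{j=0}^{r-1}\binom{r-1}{j}\lambda^{r-1-j}E_j.
\]
For $1\le j\le r-1$ we have $16k\binom{r-1}{j}\le\lambda\binom{r-1}{j-1}$. Thus the coefficient of $E_j$ on the left of \eqref{eq:best} is at least its coefficient on the right. Cancelling these terms leaves
\[
 \opt\le E_r\le16k\lambda^{r-1}e(x)+k\beta+O(\rho^{r-1}/n).\qedhere
\]
\end{proof}

\section{The testing process}\label{sec:process}

In this section and the next, $0<\eps\le\rho^r$. The process uses two constants that depend only on $k$ and $r$. The constant $B$ is fixed in Section~\ref{sec:upper}, and $A$ is then taken sufficiently large. Neither $B$ nor any implied constant depends on $A$, unless we say so. Set
\begin{gather*}
 L:=\lceil A\log(2n/\eps)\rceil,\qquad \eta:=\frac\eps L,\qquad D:=(3\cdot2^k\rho)^{r-1},\qquad \gamma:=\frac{\eta}{4D},\\
 \mathcal G:=\{\gamma,2\gamma,4\gamma,\dots\}\cap[0,2\rho].
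\end{gather*}
The elements of $\mathcal G$ are called \emph{margins}. Because $A$ is large, each quantity of order $\log(2n/\eps)+\log L$ that we meet is at most $L/100$. In particular,
\begin{equation}\label{eq:basic}
 \gamma\le\rho/4,\qquad 2^{1-L}\le\gamma/8,\qquad \log(2\rho/\gamma)\le L,\qquad |\mathcal G|\le L.
\end{equation}
For $g\in\mathcal G$ put
\[
 h_g:=\frac{L^4g}{\gamma},\qquad
 T_g:=\Bigl\lceil\frac{2^{kr+2}L^3g}{\eta}\Bigr\rceil,\qquad
 m_g:=\Bigl\lceil\frac{200\rho h_g}{g^2}\Bigr\rceil,
\]
and put $q:=\lceil16L^4/\gamma\rceil$ and $J:=\lceil2\rho qL/\eps\rceil$.

\begin{quote}
\textbf{Testing process.}\\
\textbf{Input:} Query access to $W$, the demands, and $\rho,\eps$.\\
\textbf{Output:} Accept or reject. All random choices are uniform and independent.
\begin{enumerate}
\item For each $g\in\mathcal G$, draw a \emph{pool} $P_g$ of $T_g$ tuples from $V^{r-1}$ and a list $M_g$ of $m_g$ vertices.
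\item Draw vertices $v_1,\dots,v_q$, numbers $\theta_1,\dots,\theta_q\in[0,1]$, and $J$ \emph{index tuples} from $[q]^r$.
\item For each $g\in\mathcal G$, query every member of $P_g$ together with each vertex of $M_g$ and with each $v_i$.
\item For each drawn index tuple $(i_1,\dots,i_r)$, query $(v_{i_1},\dots,v_{i_r})$.
\item Accept if and only if a certificate exists (Definition~\ref{def:certificate}).
\end{enumerate}
\end{quote}

A \emph{seed of margin $g$} consists of an integer $b\in[0,2L^3]$ and a list of at most $3L^3g/\gamma$ colored tuples, each obtained by coloring a member of $P_g$. The number of such seeds is at most
\begin{equation}\label{eq:count}
 (2L^3+1)(T_gk^{r-1}+1)^{3L^3g/\gamma}\le e^{h_g}.
\end{equation}
Let $H(v,a)$ be the number of entries of the list that hit $(v,a)$. Given $S$, the seed defines a \emph{rule} $w:V\to[0,1]$ by
\begin{equation}\label{eq:rule}
 \hat s(v):=\frac{b+\min_{a\in S}H(v,a)}{L^3},\qquad
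 w(v):=\begin{cases}\max\{1,\hat s(v)-1/L\}^{1-L},&\hat s(v)\le5/2,\\ 0,&\text{otherwise.}\end{cases}
\end{equation}
After step 3, the process can evaluate $w$ on $M_g$ and on $v_1,\dots,v_q$.

A set $X\subseteq[q]\times[k]$ \emph{violates} $(i_1,\dots,i_r)$ if there are $(i_1,a_1),\dots,(i_r,a_r)\in X$ with $W((v_{i_1},a_1),\dots,(v_{i_r},a_r))=1$. Let $\pi(X)$ be the fraction of $[q]^r$ that $X$ violates. We associate with $X$ the weighting
\[
 x_X(v,a):=\frac nq\,|\{i:v_i=v,\ (i,a)\in X\}|.
\]
It satisfies
\begin{equation}\label{eq:pi}
 |x_X|=|X|/q,\qquad \pi(X)\le e(x_X)\le k^r\pi(X).
\end{equation}

\begin{definition}[Certificate]\label{def:certificate}
A \emph{certificate} consists of a set $X\subseteq[q]\times[k]$ and, for each $S$, a margin $g(S)\in\mathcal G$ and a seed of that margin, with rule $w_S$, such that the following hold.
\begin{enumerate}
\item[(C1)] For each $S$, the average of $w_S$ over $M_{g(S)}$ is at least $\rho(S)-\gamma+\frac34g(S)$.
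\item[(C2)] Whenever $\theta_i<w_S(v_i)$, the set $X$ contains a pair $(i,a)$ with $a\in S$.
\item[(C3)] We have $|X|\le B\rho q$, and $X$ violates at most $B\eps J$ of the drawn index tuples.
\end{enumerate}
\end{definition}

The rules only say which vertices should be able to take a color from $S$. They are measured on the large lists $M_g$. The colors themselves are chosen and checked only on the small sample $v_1,\dots,v_q$, where a vertex may receive several of them.

\section{Analysis of the testing process}\label{sec:analysis}

\subsection{Balanced weightings}

Put $p:=1-1/L$ and $\sigma:=\eta/\rho$. The next lemma provides, for each $S$, a fractional set of vertices that can take a color from $S$. The same number $g_S$ measures its excess over the demand and the accuracy with which degrees must be known in order to describe it.

\begin{lemma}\label{lem:balanced}
Suppose that $\opt\le\eps$. Then there are weightings $x_S$, supported on $V\times S$, with the following properties. Write
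\[
 x:=\sum_Sx_S,\qquad u_S(v):=x_S(v,S),\qquad g_S:=\E_v\,u_S(v)^p-\rho(S)+\gamma,\qquad t_S:=\frac{g_S}{p\eta}.
\]
\begin{enumerate}
\item For all $S$ and $v$, we have $u_S(v)=\max\{1,s_S(v)\}^{-L}$, where $s_S(v):=t_S\,(d_x(v,S)+\sigma)$.
\item For all $S$, we have $\gamma\le g_S<2\rho$, $\ t_S\sigma<2$ and $|x_S|\le3\rho$. In particular $|x|^{r-1}\le D$.
\item We have $e(x)=O(\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among all families $(x_S)$ with $u_S\le1$ and $g_S>0$ for every $S$, maximize
\[
 \Phi:=\sum_S\log g_S-\frac{e(x)}{r\eta}-\frac{|x|}{\rho}.
\]
Restricting an optimal coloring $y^*$ to $V\times S$ gives an admissible family with $g_S=\gamma$ for all $S$ and $x=2^{k-1}y^*$. The maximum is attained, because $\Phi$ is continuous and tends to $-\infty$ when some $g_S$ tends to $0$.

For the first assertion, note that $u_S(v)>0$ at the maximum, since $u^p$ has infinite slope at $0$. For $a\in S$,
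\[
 \frac{\partial\Phi}{\partial x_S(v,a)}=\frac{p}{ng_S}\Bigl(u_S(v)^{-1/L}-t_S\,(d_x(v,a)+\sigma)\Bigr).
\]
Some coordinate $x_S(v,a)$ is positive and may be decreased, so $u_S(v)^{-1/L}\ge s_S(v)$. If $u_S(v)<1$, then the coordinate of least degree may be increased, so equality holds. This proves the formula for $u_S$.

For the second assertion, suppose that $t_S\sigma\ge2$, that is, $g_S\ge2p\rho$. Then $s_S\ge2$ everywhere and $u_S^p\le2^{1-L}$. By \eqref{eq:basic} this gives $g_S\le9\gamma/8<2p\rho$, a contradiction. Hence $t_S\sigma<2$ and $g_S<2\rho$. It follows that
\[
 |x_S|\le\E_v\,u_S(v)^p\le g_S+\rho(S)\le3\rho,
\]
and so $d_x\le|x|^{r-1}\le D$. Also $\sigma\le\rho^{r-1}\le D$. If $g_S<\gamma$, then $t_S<2\gamma/\eta=1/(2D)$, so $s_S\le1$ and $u_S=1$ everywhere. But then $g_S=1-\rho(S)+\gamma\ge\gamma$, again a contradiction.

For the third assertion, compare the maximizer with the family obtained from $y^*$. This gives
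\[
 \frac{e(x)}{r\eta}\le\sum_S\log\frac{g_S}{\gamma}+\frac{2^{kr}\eps}{r\eta}+2^k\le2^k(L+1)+\frac{2^{kr}\eps}{r\eta}.
\]
Since $\eta L=\eps$, we obtain $e(x)=O(\eps)$.
\end{proof}

\subsection{The seed lemma}

\begin{lemma}\label{lem:seed}
Suppose that $\opt\le\eps$, and fix weightings as in Lemma~\ref{lem:balanced}. Let $g(S)\in\mathcal G$ satisfy $g(S)\le g_S<2g(S)$. With probability at least $0.99$ over the pools, for every $S$ there is a seed of margin $g(S)$ whose rule satisfies
\[
 w_S(v)\le23\,u_S(v)\quad\text{for all }v,\qquad
 \E_v\,w_S(v)\ge\rho(S)-\gamma+\tfrac78g(S).
\]
\end{lemma}

\begin{proof}
Fix $S$ and write $g=g(S)$ and $t=t_S$, so that $t\le4g/\eta$. We choose a seed at random. Put $b:=\lfloor L^3t\sigma\rfloor\le2L^3$ and $\kappa:=L^3t/T_g\le2^{-kr}$. Independently for each member $(v'_2,\dots,v'_r)$ of $P_g$, add it to the list with colors $(a_2,\dots,a_r)$ with probability $\kappa\prod_{i=2}^rx(v'_i,a_i)$, and omit it with the remaining probability. This is possible because $x(v,[k])\le2^k$ for every $v$.

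Over the choice of both the pool and the list, the length of the list is binomial with mean $L^3t|x|^{r-1}\le L^3g/\gamma$. By \eqref{eq:mult}, it is at most $3L^3g/\gamma$ except with probability $e^{-L^3}$.

Each $H(v,a)$ is binomial with mean $\mu=L^3t\,d_x(v,a)$. If $\mu\le8L^3$, then \eqref{eq:add} gives $|H(v,a)-\mu|\le L^2/2$ except with probability $2e^{-L/96}$. If $\mu>8L^3$, then \eqref{eq:mult} gives $H(v,a)>3L^3$ except with probability $e^{-L^3}$. Take a union bound over $v$, $a$ and $S$. With probability at least $0.99$, all the lists are short enough and
\begin{equation}\label{eq:close}
 \bigl|\min\{\hat s(v),3\}-\min\{s_S(v),3\}\bigr|\le1/L\qquad\text{for all }v\text{ and }S,
\end{equation}
where $\hat s$ is defined by \eqref{eq:rule} from the seed for $S$.

Assume \eqref{eq:close}, fix $v$, and write $s=s_S(v)$, $\hat s=\hat s(v)$ and $u=u_S(v)$. By Lemma~\ref{lem:balanced},
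\[
 u^p=\max\{1,s\}^{1-L}=u\max\{1,s\}.
\]
If $s\le2$, then $\hat s\le5/2$ and $\hat s-1/L\le s$, so $w_S(v)\ge u^p$. If $s>2$, then $u^p\le2^{1-L}\le g/8$. Hence
\[
 \E_v\,w_S(v)\ge\E_v\,u_S(v)^p-g/8\ge\rho(S)-\gamma+\tfrac78g.
\]
Finally, if $w_S(v)>0$, then $\hat s\le5/2$, so $s\le\hat s+1/L<3$. Therefore $\max\{1,s\}\le(1+2/L)\max\{1,\hat s-1/L\}$, and $w_S(v)\le e^2u^p\le3e^2u\le23u$.
\end{proof}

\subsection{Sampling stability}

The weighting $z$ in the reconstruction lemma depends on the sample, so we need an estimate that is uniform in $z$. The union bound below involves one rule at a time. The error for a rule is thus proportional to its own margin, even if other rules in the certificate have much longer seeds.

\begin{lemma}\label{lem:stability}
With probability at least $0.99$, the following holds for every $S$, every rule $w$ defined by $S$ and a seed of any margin $g$, every weighting $z$, and every $\tau$ with $0<\tau\le Z:=|z|^{r-1}$:
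\[
 \E_v\bigl[w(v)\one[d_z(v,S)\ge8\tau]\bigr]\le\frac2q\bigl|\{i:\theta_i<w(v_i),\ d_z(v_i,S)>\tau\}\bigr|+\frac g4+\frac{8L^2Z}{q\tau}.
\]
\end{lemma}

\begin{proof}
Condition on the pools. For any list of $j\ge1$ colored tuples, not necessarily from a pool, consider the set of vertices $v$ such that $(v,a)$ is hit at least $3L$ times for every $a\in S$. Let $\mathcal Y_{S,j}$ be the family of these sets. Its size is at most $(nk)^{(r-1)j}\le e^{jL}$.

For fixed $w$ and $Y\in\mathcal Y_{S,j}$, the number of $i$ with $v_i\in Y$ and $\theta_i<w(v_i)$ is binomial with mean $q\,\E_v[w(v)\one_Y(v)]$. By \eqref{eq:mult},
\begin{equation}\label{eq:uniform}
 \E_v[w(v)\one_Y(v)]\le\frac2q\bigl|\{i:v_i\in Y,\ \theta_i<w(v_i)\}\bigr|+\frac{4h_g+4jL}{q}
\end{equation}
except with probability $e^{-2h_g-2jL}$. By \eqref{eq:count}, the probability that \eqref{eq:uniform} fails for some choice of $S$, $g$, seed, $j$ and $Y$ is at most $2^k\sum_g\sum_je^{-h_g-jL}\le0.01$.

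Now let $z$ and $\tau$ be given, and put $j:=\lceil LZ/\tau\rceil\le2LZ/\tau$. Draw $j$ colored tuples, choosing every entry independently with probability proportional to $z$. The number of them that hit $\omega$ is binomial with mean $jd_z(\omega)/Z$. This mean is at most $L+1$ if $d_z(\omega)\le\tau$, and at least $8L$ if $d_z(\omega)\ge8\tau$. By \eqref{eq:mult}, except with probability $e^{-L/2}$, the number is less than $3L$ in the first case and more than $3L$ in the second. Since $nke^{-L/2}<1$, some list works for all $\omega$. It gives a set $Y\in\mathcal Y_{S,j}$ with
\[
 \{v:d_z(v,S)\ge8\tau\}\subseteq Y\subseteq\{v:d_z(v,S)>\tau\}.
\]
Apply \eqref{eq:uniform} to this set and use $4h_g/q\le g/4$.
\end{proof}

\section{Query upper bound}\label{sec:upper}

\begin{proposition}\label{prop:upper}
There is $K=K(k,r)$ such that for $0<\eps\le\rho^r$ there is a non-adaptive algorithm that makes $O(\rho^r\eps^{-2}L^{10})$ queries and, with probability at least $0.9$, accepts if $\opt\le\eps$ and rejects if $\opt>K\eps$. The distribution of its queries does not depend on the individual demands.
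\end{proposition}

\begin{proof}
\textbf{Small instances.}
Suppose first that $n<\rho^{r-1}/\eps$. There are at most $(nk+1)^{\rho n}\le e^{\rho nL}$ feasible colorings. Query $J':=\lceil(\rho n+1)L/\eps\rceil=O(\rho^rL/\eps^2)$ random tuples, and accept if at most $3\eps J'$ of them contribute to the cost of some feasible coloring. By \eqref{eq:mult}, a coloring of cost at most $\eps$ fails this check with probability at most $e^{-L}$. A coloring of cost more than $8\eps$ passes it with probability at most $e^{-\rho nL-L}$. A union bound settles this case.

From now on $n\ge\rho^{r-1}/\eps\ge1/\rho$, and we run the testing process.

\textbf{Counting the queries.}
Since $\gamma\le g\le2\rho$, we have $m_g+q=O(\rho L^4/(g\gamma))$ and $T_g=O(L^3g/\eta)$. Each margin therefore contributes
\[
 (m_g+q)T_g=O\Bigl(\frac{\rho L^7}{\gamma\eta}\Bigr)=O\Bigl(\frac{\rho^rL^9}{\eps^2}\Bigr)
\]
queries to step 3, and there are at most $L$ margins. Step 4 makes $J=O(\rho^rL^6/\eps^2)$ queries.

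\textbf{A cheap coloring gives a certificate.}
Suppose that $\opt\le\eps$. Condition on pools for which Lemma~\ref{lem:seed} succeeds, and fix the seeds it provides. These are independent of the other random choices. Each $w_S$ has mean at most $23|x_S|\le69\rho$. By \eqref{eq:add}, its average over $M_{g(S)}$ is within $g(S)/8$ of its mean except with probability $2\exp(-\Omega(h_{g(S)}))$. So (C1) holds with probability at least $0.99$.

We construct $X$ at random. Whenever $\theta_i<w_S(v_i)$, choose $a\in S$ with probability $x_S(v_i,a)/u_S(v_i)$ and put $(i,a)$ into $X$. Then (C2) holds, and
\[
 \Pr[(i,a)\in X\mid v_i]\le\sum_Sw_S(v_i)\frac{x_S(v_i,a)}{u_S(v_i)}\le23\,x(v_i,a).
\]
Different indices behave independently, and a tuple with a repeated index is never violated. Hence
\[
 \E|X|\le23q|x|=O(\rho q),\qquad \E\,\pi(X)\le23^re(x)=O(\eps).
\]
By Markov's inequality, there is a constant $B=B(k,r)$ for which (C3) holds with probability at least $0.98$. This fixes $B$. The process accepts with probability at least $0.96$.

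\textbf{A certificate gives a cheap coloring.}
We use three events, each of probability at least $0.99$. The first is the event of Lemma~\ref{lem:stability}.

The second is that every rule that passes (C1) for a set $S$ at a margin $g$ satisfies
\begin{equation}\label{eq:size}
 \E_v\,w(v)\ge\rho(S)-\gamma+g/2.
\end{equation}
To bound its failure probability, condition on the pools. A rule that violates \eqref{eq:size} has mean at most $2\rho$. By \eqref{eq:add}, it passes (C1) with probability at most $2\exp(-m_gg^2/(96\rho))\le2e^{-2h_g}$. Now use \eqref{eq:count} and a union bound.

The third is that every $X$ that satisfies (C3) has $\pi(X)\le2(B+1)\eps$. Here we condition on $v_1,\dots,v_q$. There are at most $(qk+1)^{B\rho q}\le e^{\rho qL}$ sets of size at most $B\rho q$. By \eqref{eq:mult}, each of them violates more than $J\pi(X)/2-\eps J$ drawn tuples, except with probability $e^{-\eps J}\le e^{-2\rho qL}$. As $\rho q\ge1$, a union bound applies.

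Suppose that all three events occur and that a certificate exists. We show that $\opt=O(\eps)$, which will finish the proof. Put $x:=x_X$. By \eqref{eq:pi}, we have $|x|\le B\rho$ and $e(x)=O(\eps)$. Let $z$ be a weighting with $|z|\le(1+\lambda B)\rho$, put $Z:=|z|^{r-1}=O(D)$, and define
\[
 f(\tau):=\frac1q\bigl|\{(i,a)\in X:d_z(v_i,a)>\tau\}\bigr|.
\]
Then $\int_0^\infty f(\tau)\,d\tau=\langle x,d_z\rangle$.

Fix $S$ and $0<\tau\le Z$. By (C2), every index $i$ with $\theta_i<w_S(v_i)$ and $d_z(v_i,S)>\tau$ contributes a pair to $f(\tau)$. Since $w_S\le1$, Lemma~\ref{lem:stability} and \eqref{eq:size} give
\[
 \frac1n|\{v:d_z(v,S)\le8\tau\}|\ge\rho(S)-\gamma+\frac{g(S)}2-2f(\tau)-\frac{g(S)}4-\frac{8L^2Z}{q\tau}.
\]
The margin absorbs the error caused by the number of seeds, and we obtain
\[
 \Delta_z(8\tau)\le\gamma+2f(\tau)+\frac{8L^2Z}{q\tau}.
\]
Use this bound for $\eps\le\tau\le Z$, and the bound $\Delta_z\le1$ for $\tau<\eps$. As $\log(Z/\eps)\le L$,
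\[
 \int_0^\infty\Delta_z(\tau)\,d\tau=8\int_0^Z\Delta_z(8\tau)\,d\tau\le8\Bigl(\eps+\gamma Z+2\langle x,d_z\rangle+\frac{8L^3Z}{q}\Bigr).
\]
Both $\gamma Z$ and $L^3Z/q$ are $O(\eps)$. So \eqref{eq:hyp} holds with $\beta=O(\eps)$. Since $\rho^{r-1}/n\le\eps$, Lemma~\ref{lem:reconstruction} gives $\opt=O(\eps)$.
\end{proof}

In the remaining proofs, implied constants may depend on $A=A(k,r)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Always $\opt\le\rho^r$, so if $\eps>\rho^r$ we accept without making any query. Otherwise put $\eps':=\eps/(2K+2)$. If $n>(\eps')^{-C_0}$, pass to the random subset given by Lemma~\ref{lem:range} for $\eps'$. With probability at least $0.99$ this changes the optimum by at most $\eps'$. Now apply Proposition~\ref{prop:upper} with $2\eps'$ in place of $\eps$. The instance has at most $(\eps')^{-C_0}$ vertices, so $L=O(\log(1/\eps))$. With probability at least $0.89$, the algorithm accepts if $\opt\le\eps'$ and rejects if $\opt\ge\eps$.
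\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:clique}]
If $\rho n\le1$, every input has a $\rho$-clique. Otherwise $\lceil\rho n\rceil/n\le\min\{1,2\rho\}$, and we apply Theorem~\ref{thm:main} to the instance in Lemma~\ref{lem:distance}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:partition}]
Let $W((u,a),(v,b))=1$ when $u\ne v$ and the pair $uv$ disagrees with the pattern prescribed for classes $a$ and $b$. The distance of the graph from the property, divided by $n^2$, is half the minimum of $\opt$ over the allowed size vectors.

Let $\delta$ be a small constant multiple of $\eps$. Divide $[0,1]^k$ into cubes of side $\delta$, and choose one allowed demand vector from each cube that contains one. By Lemma~\ref{lem:distance}, restricting to these $O(\eps^{-k})$ vectors raises the minimum by at most $2k\delta$. Run the algorithm of Theorem~\ref{thm:main} with $\rho=1$ for all of them on the same queries. Repeat this $O(\log(1/\eps))$ times, take the majority answer for each vector, and accept if some vector is accepted. A union bound over the vectors completes the proof.
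\end{proof}

\section{Query lower bound}\label{sec:lower}

We hide about $\rho^{-r}$ independent coins in the input. Each coin governs the size of one candidate clique, and each query tosses at most one coin.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:clique}]
Let $c_1=c_1(r)$ be a small constant and put $\delta:=\eps/(c_1\rho^r)$. We may assume that $\delta\le1/4$. Let $n$ be large in terms of $r,\rho,\eps$, and put
\[
 s:=\lceil\rho n\rceil,\qquad b:=\Bigl\lfloor\frac{s}{r-1/2}\Bigr\rfloor,\qquad R:=\Bigl\lfloor\frac{n}{rb}\Bigr\rfloor\ge\frac1{3\rho}.
\]

\textbf{The construction.}
Fix disjoint \emph{parts} $V^h_i$ of size $b$, for $h\in[r]$ and $i\in[R]$. The parts with the same $h$ form \emph{group} $h$, and the vertices outside all parts are \emph{leftover}. For every $\mathbf i=(i_1,\dots,i_r)\in[R]^r$ and every $v\in V^r_{i_r}$ there is a bit $\chi(\mathbf i,v)$. An $r$-set is a non-edge exactly when one of the following holds.
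\begin{enumerate}
\item It contains a leftover vertex.
\item It meets two different parts of the same group.
\item It is $\{v_1,\dots,v_r\}$ with $v_h\in V^h_{i_h}$ for all $h$, and $\chi(\mathbf i,v_r)=0$.
\end{enumerate}
Under the distribution $\mathbb P_0$, the bits are independent and equal $1$ with probability $1/2-\delta$. Under $\mathbb P_{\mathbf i}$, the bits with first argument $\mathbf i$ instead equal $1$ with probability $1/2+\delta$.

The parts $V^1_{i_1},\dots,V^{r-1}_{i_{r-1}}$ and the vertices $v\in V^r_{i_r}$ with $\chi(\mathbf i,v)=1$ together form a clique. Under $\mathbb P_{\mathbf i}$, this clique has at least $s$ vertices with probability $1-o(1)$ as $n\to\infty$.

\textbf{Inputs from $\mathbb P_0$ are far.}
With probability $1-o(1)$, for every $\mathbf i$ at most $(1-\delta)b/2$ of the bits $\chi(\mathbf i,\cdot)$ equal $1$. Assume this, and suppose that an $s$-set $U$ contains fewer than $c_1\delta s^r$ non-edges. Let $u_0$ be the number of leftover vertices in $U$. Let $u_h$ be the number of its vertices in group $h$, and let $u_h'$ be its largest intersection with a part of that group.

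Every vertex of $U$ in group $h$ has at least $u_h-u'_h$ partners in $U$ from other parts of the group. Counting non-edges of the first two kinds gives
\[
 u_0=O(c_1\delta s),\qquad u_h(u_h-u'_h)=O(c_1\delta s^2).
\]
In particular $u_h-u'_h=O(\sqrt{c_1}\,s)$, so $\sum_hu'_h\ge s-b/8$ if $c_1$ is small. Since $u'_h\le b$ and $s\ge(r-1/2)b$, each $u_h'$ is at least $3b/8$. The second estimate now improves to $u_h-u'_h=O(c_1\delta s)$. Hence $\sum_hu'_h\ge s-\delta b/4$, and so $u'_r\ge b/2-\delta b/4$.

Let $\mathbf i$ index parts that attain the maxima $u_h'$. At least $\delta b/4$ vertices $v\in U\cap V^r_{i_r}$ have $\chi(\mathbf i,v)=0$. They give at least $(\delta b/4)(3b/8)^{r-1}$ non-edges of the third kind, which exceeds $c_1\delta s^r$ if $c_1$ is small. This is a contradiction. Thus every $s$-set contains at least $c_1\delta s^r\ge\eps n^r$ non-edges, and the input is $\eps$-far.

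\textbf{The distributions are hard to distinguish.}
Consider a tester that makes at most $Q$ queries. Each query reveals at most one bit. So for some $\mathbf i$, the expected number under $\mathbb P_0$ of revealed bits with first argument $\mathbf i$ is at most $Q/R^r$. By the chain rule, the Kullback--Leibler divergence of the transcript under $\mathbb P_0$ from the transcript under $\mathbb P_{\mathbf i}$ is at most
\[
 \frac{Q}{R^r}\cdot2\delta\log\frac{1+2\delta}{1-2\delta}\le\frac{16\delta^2Q}{R^r}.
\]
The two acceptance probabilities differ by at least $1/3-o(1)\ge1/4$. By Pinsker's inequality, the divergence is at least $1/8$. Therefore
\[
 Q\ge\frac{R^r}{128\delta^2}=\Omega\Bigl(\frac{\rho^r}{\eps^2}\Bigr).\qedhere
\]
\end{proof}

\section{Concluding remarks}

In the container arguments of~\cite{BS23,Xu}, the fingerprint is selected greedily from the whole sample. It is short, but the tester does not know where it lies, and so reads many pairs that the proof never uses. A seed is a random sample from a balanced weighting, so it can be found in a pool whose size exceeds its own by only a logarithmic factor when $\rho$ is constant. The price is that it describes a set of small cost, not of zero cost, and this is why Lemma~\ref{lem:reconstruction} has to tolerate conflicts. The appendix illustrates the point.

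The saving in queries does not require extra vertices. For graphs, the testing process touches $O(q+\sum_g(m_g+T_g))=\tilde O(\rho^3/\eps^2)$ vertices. It is therefore nearly optimal in both measures at once.

Three questions remain. We have not determined the logarithmic factors in Theorem~\ref{thm:clique}, and the exponent $10$ is not optimized. Our proof treats every subset of the colors separately, so the constant in Theorem~\ref{thm:main} grows at least exponentially with $k$, and we do not know whether it can be made polynomial. We also do not know whether the gap between $\eps/C$ and $\eps$ can be narrowed to a factor $1+\delta$, for every fixed $\delta>0$, with $\tilde O(1/\eps^2)$ queries.

\section*{Statement on AI usage}

The proofs and the text of this paper were produced by an AI system. They have not been checked by a human referee or by a proof assistant.

\section*{Appendix: A Worked Example of the Choice of Margin}

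This example is an illustration and is not used in the proofs. Let $k=1$ and $r=2$, and let $W$ be the adjacency function of a graph, so that we look for an independent set. Split $V$ into halves $I$ and $I'$, and demand $n/2$ vertices. Let $I$ be independent, let $I'$ be a clique, and join the halves by a $\delta n$-regular bipartite graph, where $\eps\le\delta\le1/2$ and $\eps$ is small. We ignore logarithmic factors and terms of order $1/n$.

Let $x$ equal $1$ on $I$ and $2g$ on $I'$. Its mass exceeds the demand by $g$, and
\[
 d_x=2g\delta\ \text{ on }I,\qquad d_x=\delta+g\ \text{ on }I',\qquad e(x)=2g\delta+g^2.
\]
The largest margin of cost $O(\eps)$ is thus of order $g=\min\{\eps/\delta,\sqrt\eps\}$. For this $g$, the degrees are at most $2\eps$ on $I$ and at least $\eps/g$ on $I'$. A pool of $t=g/\eps$ vertices tells the two halves apart. Measuring all rules to accuracy $g$ takes $t/g^2$ vertices, for a total of $t^2/g^2=1/\eps^2$ queries, whatever the value of $\delta$.

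Case 1: $\delta\ge\sqrt\eps$. Then $t=1/\delta$, and a seed drawn from the true solution $I$ would work equally well.

Case 2: $\delta\ll\sqrt\eps$. A seed drawn from $I$ would need a pool of $1/\delta$ vertices to detect $I'$, while the margin is only $\sqrt\eps$. The same count would give $1/(\delta^2\eps)$ queries, which is $1/\eps^3$ when $\delta=\eps$. The weighting $x$ does better because its small mass on $I'$ raises the degrees there from $\delta$ to about $\sqrt\eps$. Lemma~\ref{lem:balanced} finds an adjustment of this kind in every instance.

\end{document}
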